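\documentclass{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb{R}}
\newcommand{\complex}{\mathbb{C}}
\newcommand{\ca}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[From a flat vortex sheet to dimension two]{From a Flat Vortex Sheet to Nonnegative Vorticity of Hausdorff Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a weak solution of the unforced two-dimensional Euler equations, periodic in one direction, whose vorticity is a flat vortex sheet initially and a nonnegative measure at all times. The sheet breaks at once into a Cantor set of arbitrarily small dimension. After an arbitrarily short time this dust settles into a steady shear flow whose vorticity has support of Hausdorff dimension two. The kinetic energy stays below its initial value. Thus the dimension bound proposed by Lopes Filho, Nussenzveig Lopes and Schochet fails in Delort's class of weak solutions. The construction uses an infinite hierarchy of vortex triples, each steered by the quadrupole moments of its three members.
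\end{abstract}

\maketitle

\section{Introduction}

A vortex sheet can be followed as a curve or as a measure. As a curve it obeys the Birkhoff-Rott equation, which describes the flow precisely but presupposes that the sheet remains a curve. As a measure it obeys the weak form of the Euler equations. When the vorticity has one sign, Delort's theorem \cite{delort} provides a global weak solution, but the theorem says nothing about the set on which the vorticity lives.

Lopes Filho, Nussenzveig Lopes and Schochet \cite{LNS} proved that the two descriptions agree as long as the vorticity is a square-integrable density on a regular curve. They then asked how much of this structure survives without being assumed. Their problem is to show that a Delort solution issuing from a smooth sheet has, at almost every time, a support of Lebesgue measure zero or, in a stronger form, of Hausdorff dimension less than two.

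The purpose of this article is to show that the stronger statement is false in Delort's class, by which we mean the weak solutions with nonnegative vorticity and locally finite energy. Our initial datum is the flat periodic sheet of constant strength. During a time interval $(0,T)$, as short as we please, the vorticity is carried by a Cantor set of arbitrarily small dimension, and the Birkhoff-Rott integral diverges at every point of that set. For $t\geq T$ the flow is a steady shear made of a Cantor family of flat sheets. The dimension of its support can be any number in $(1,2]$. The energy is smaller than its initial value at every positive time. The precise statement is Theorem \ref{main}.

The result has two limitations. Our supports have measure zero, so the weaker form of the problem remains open. Also, our solution is a limit of point vortex systems under a force that tends to zero, and we do not know whether it is a limit of smooth unforced flows, as in Delort's proof. What we show is that no dimension bound follows from the equation, the sign of the vorticity and the bound by the initial energy.

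We recall the earlier work that bears on the question. Analytic sheets remain analytic for a short time \cite{SSBF} and can form curvature singularities \cite{moore,DR,CO}. Sheets of modest regularity are automatically analytic \cite{lebeau,wu}. Logarithmic and algebraic spiral sheets have been shown to solve the Euler equations \cite{CKO,SWZ}. In all these examples the support has dimension one. Nonnegative measures of finite energy can live on sets of very small dimension \cite{jamroz}, but that is a statement about a single instant. Convex integration produces solutions in which a sheet opens into a turbulent zone \cite{szekelyhidi,MS}, with no bound on the vorticity as a measure. Recently Li \cite{li} and Demmel and Wiedemann \cite{DW}, building on \cite{BCK}, obtained solutions with integrable vorticity from arbitrary sheet data. Their building blocks are dipoles, which do not preserve the sign of the vorticity. The recent nonuniqueness theorems \cite{choi,coiculescu,HQSZ} concern absolutely continuous vorticity.

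The sign is the main obstacle. Delort's class is closed under weak limits with bounded energy, so arbitrarily fine oscillations cannot absorb an error of fixed size. We use instead a hierarchy with a fixed ratio between scales. A tight triple of vortices acts on its neighbors like a point vortex together with a small quadrupole. Usually the quadrupole spins rapidly and averages out. Near a resonance of the three vortex problem it does not, and its mean depends very sensitively on the energy of the triple. A weak control on the triple therefore yields a much stronger control on its neighbors. If each member of the triple is itself such a triple, the control is supplied from within, and in the limit of infinitely many levels no force remains.

The idea of producing the force at one scale from motion at the next goes back to Shnirelman \cite{shnirelman}. The interaction of vortices through their second moments appears in \cite{MZS}. The reduction of a resonance to a pendulum, and the computation of resonant averages by a Melnikov integral, are classical \cite{AKN,GH}. For the control of point vortices by an external vortex see \cite{DG}, and for a topological passage from approximate to exact control in a fluid problem see \cite{GKS}. The final passage to the limit is Schochet's \cite{S,S2}.

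Five sections follow. Section 2 contains the weak formulation and two facts about three point vortices. In Section 3 we build the hierarchical clusters, and in Section 4 we use them to merge and separate periodic rows. Section 5 contains the statement and proof of the main theorem. We close with some open problems.

\section{The equations of motion}

This section has three parts. The first fixes the notion of weak solution. The other two treat three identical point vortices, in the plane and on the cylinder.

\subsection{Weak solutions}

We work on the cylinder $\complex/\pi\mathbb{Z}$, with $z=x+iy$, and $\omega$ denotes the vorticity divided by $2\pi$. The velocity $u=u_1+iu_2$ is given by
\begin{equation}\label{BS}
\ol{u(z)}=\frac1i\int\cot(z-z')\,d\omega(z').
\end{equation}
For a test function $\psi$ write $\nabla\psi=\psi_x+i\psi_y$ and
\[
H_\psi(z,z')=\tfrac12\im\big[\cot(z-z')\,(\nabla\psi(z)-\nabla\psi(z'))\big],\qquad H_\psi(z,z)=0.
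\]
This kernel is bounded, and it is continuous off the diagonal. The weak vorticity formulation of the Euler equations is
\begin{equation}\label{weak}
\int\psi\,d\omega(t)-\int\psi\,d\omega(0)=\int_0^t\!\iint H_\psi\,d\omega(t')\,d\omega(t')\,dt'.
\end{equation}
Point vortex solutions satisfy \eqref{weak}. When $u$ is bounded in $L^2_{loc}$, \eqref{weak} is equivalent to the weak velocity formulation \cite{delort,S}.

We measure the energy by
\begin{equation}\label{energy}
\begin{aligned}
\ca{E}(\omega)&=-\iint\log|2\sin(z-z')|\,d\omega\,d\omega\\
&=\iint\Lambda(z-z')\,d\omega\,d\omega-\iint|y-y'|\,d\omega\,d\omega,
\end{aligned}
\end{equation}
where $\Lambda(z)=-\log|1-e^{2ix-2|y|}|$. If $u_0$ is the velocity of the flat sheet of the same mass, then $2\pi\ca{E}=\int(|u|^2-|u_0|^2)$. Moreover, $2\pi\iint\Lambda\,d\omega\,d\omega$ is the squared $L^2$ distance from $u$ to its horizontal average.

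\begin{definition}
A \emph{solution in Delort's class} is a weakly continuous family $\omega(t)$, $t\geq0$, of nonnegative finite measures, supported in a fixed compact set, such that $\ca{E}(\omega(t))$ is bounded and \eqref{weak} holds for every smooth $\psi$.
\end{definition}

The equations are invariant under the mirror symmetry $(z,t)\mapsto(-\bar z,-t)$.

\subsection{Three vortices in the plane}

Let $\xi=(\xi_1,\xi_2,\xi_3)$ with $\sum\xi_j=0$, and let a prime denote the derivative in a time $\tau$. We call
\begin{equation}\label{free}
\ol{\xi_j}{}'=\frac1i\sum_{k\neq j}\frac1{\xi_j-\xi_k}
\end{equation}
the \emph{free flow}, and we write $\ca{L}$ for differentiation along it. Set
\[
N=\frac13\sum|\xi_j|^2,\quad Q=\frac13\sum\xi_j^2,\quad
h=\frac{\prod_{j<k}|\xi_j-\xi_k|^2}{27N^3},\quad e_j=\sum_{k\ne j}\frac1{(\xi_j-\xi_k)^2}.
\]
Both $N$ and $h$ are conserved. Modulo rotations and dilations the configurations form a sphere, on which the phase portrait is well known \cite{aref}. The maximum $h=1$ is attained at the two equilateral triangles. The three equally spaced collinear configurations are nondegenerate saddles, with $h=1/2$. Each level in $(1/2,1)$ consists of two closed orbits, which are exchanged by relabeling the vortices. We always label so as to be in one fixed hemisphere.

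\begin{lemma}\label{resonance}
There are values $h_*>1/2$, arbitrarily close to $1/2$, with the following property. On the universal cover of a neighborhood of $\{h=h_*\}$ there are smooth coordinates $(N,h,\varphi,\theta)$ such that $\varphi$ and $\theta$ are invariant under dilations, $\xi$ is $4\pi$-periodic in both, $e^{i\theta}$ is a function of $\xi$, and the free flow is
\[
\varphi'=\Omega(h)/N,\qquad\theta'=\nu(h)/N,
\]
with $\Omega>0$, $\nu(h_*)=0$ and $\partial_h\nu(h_*)<0$. On the level $h_*$ the function $Q/N$ is periodic in time, with mean $c_0e^{i\theta}$ for a constant $c_0>0$.
\end{lemma}

\begin{proof}
Take $N=1$ and write $\xi_j=Ae^{2\pi ij/3}+Be^{-2\pi ij/3}$. Then $|A|^2+|B|^2=1$, $Q=2AB$ and $h=|\Delta|^2$, where $\Delta=A^3-B^3$. System \eqref{free} becomes $A'=i\bar A^2/\bar\Delta$, $B'=-i\bar B^2/\bar\Delta$. In terms of $v=|A|^2-|B|^2>0$ we find $|Q|^2=1-v^2$ and
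\begin{equation}\label{reduced}
\begin{aligned}
4h^2v'^2&=(1-v^2)^3-(1+3v^2-4h)^2,\\
2h\,(\arg Q)'&=1+v^2-\frac{1+3v^2-4h}{1-v^2}.
\end{aligned}
\end{equation}
Let $\Pi(h)$ be the period of $v$, which is a third of the period on the sphere, and let $\chi(h)$ be the increment of $\arg Q$ in this time. At the saddles $v=0$ and $(\arg Q)'=2$. The usual expansion of a period integral near a nondegenerate saddle gives $\chi=-\chi_1(h)\log(h-1/2)+\chi_2(h)$, with $\chi_1,\chi_2$ analytic at $1/2$ and $\chi_1(1/2)>0$. Hence for each large integer $n$ there is an $h_n$ with $\chi(h_n)=2\pi n$ and $\partial_h\chi(h_n)<0$, and $h_n\to1/2$.

On the level $h_n$ the function $Q$ has period $\Pi$. Place the maximum of $v$ at $\tau=0$ and rotate so that $Q(0)>0$. Then
\begin{equation}\label{mean}
\int_{-\Pi/2}^{\Pi/2}Q\,d\tau=\int_{-\Pi/2}^{\Pi/2}\Big(Q-\frac{Q'}{2i}\Big)d\tau .
\end{equation}
By \eqref{reduced} we have $h-1/2=O(v^2)$ along the orbit, and the last integrand is $O(v^2)=O(e^{-c|\tau|})$, uniformly in $n$. For $h=1/2$ the solution of \eqref{reduced} is
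\[
v^{-2}=1+\tfrac2{\sqrt3}\cosh(2\sqrt3\,\tau),\qquad
Q=\tfrac12e^{2i\tau}\Big(\sqrt3-i\tanh\big(\sqrt3\,\tau-\tfrac{i\pi}{12}\big)\Big).
\]
By dominated convergence, \eqref{mean} tends to
\[
\frac{\sqrt3}4\int_\real e^{2i\tau}\sech^2\big(\sqrt3\,\tau-\tfrac{i\pi}{12}\big)\,d\tau .
\]
A shift of the contour shows that this is not zero, because the Fourier transform of $\sech^2$ has no real zeros. Take $h_*=h_n$ with $n$ large.

Let $\varphi$ be the angle variable on the sphere, so that $\Omega=2\pi/(3\Pi)$. Put $\theta=\arg Q-3n\varphi-g(h,\varphi)$, where the $2\pi$-periodic function $g$ removes the oscillating part of $(\arg Q)'$. Then $\nu=(\chi-2\pi n)/\Pi$. On the level $h_*$, the mean of $Q$ and the function $e^{i\theta}$ are both constant along the flow, and they transform in the same way under rotations. Their ratio is therefore a nonzero constant, which we make positive by adding a constant to $g$.
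\end{proof}

The function $e_j$ vanishes only at right isosceles triangles, where $h=27/32$. At a saddle, $N|e_j|$ equals $4/3$ for the middle vortex and $5/6$ for the other two, and each vortex is in the middle at one saddle. We fix $h_*$ so close to $1/2$ that, on all levels from $1/2$ to slightly beyond $h_*$, each $N|e_j|$ is bounded below and varies by at least $1/4$.

\subsection{Three vortices on the cylinder}

For three vortices of mass one at $X_1,X_2,X_3$ put
\[
Z=\tfrac12(X_3-X_1),\qquad\zeta=X_2-\tfrac12(X_1+X_3).
\]
The set $\zeta=0$ is invariant. On it,
\begin{equation}\label{sym}
\dot{\ol Z}=\frac1i(\cot Z+\cot2Z),
\end{equation}
and $J=\log|\sin^3Z\cos Z|$ is conserved. The only critical points are the saddles $\pm\pi/3$, with a common value $J_c$. The set $\{J<J_c\}$ consists of two wells, around $0$ and around $\pi/2$, and lies in $|\im Z|<1$. The orbits above the wells travel to the left around the cylinder. Let $\ca{Z}$ be the union of $\{J\geq J_c,\ \im Z\geq0\}$ and the closure of the well around $0$, with $0$ removed. The strains felt by the three vortices are
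\[
S_1=S_3=\frac13+\frac1{\sin^2Z}+\frac1{\sin^22Z},\qquad S_2=\frac13+\frac2{\sin^2Z},
\]
where the term $1/3$ is due to the periodic images of the vortex itself. Put $F=\ol{S_1}\cot''Z$, where $\cot''Z=2\cos Z/\sin^3Z$. To treat the two ends of $\ca{Z}$ uniformly we introduce
\begin{equation}\label{units}
s=\min\big\{\tfrac12,\sqrt{2/3}\,e^{J/3}\big\},\qquad\mu=\min\{1,e^{-2\im Z}\},\qquad d\sigma=dt/s^2 .
\end{equation}
Note that $s=1/2$ when $J\geq J_c$, and that $s^2/\sin^2Z$ and $s^5F$ are $O(\mu)$ on $\ca{Z}$.

\begin{lemma}\label{control}
Let $Z$ be a solution of \eqref{sym} in $\ca{Z}$.
\begin{enumerate}
\item For every $Y_1\in\complex$ there is a real function $a(\sigma)$ on $[0,1]$, vanishing at the endpoints and with Lipschitz constant at most $C|Y_1|$, which takes the solution of
\begin{equation}\label{transv}
\frac{d\ol Y}{d\sigma}=\frac{3is^2}{\sin^2Z}\,Y+i\,a\,s^5F
\end{equation}
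from $Y(0)=0$ to $Y(1)=\mu(0)Y_1$. The constant $C$ is absolute. The same holds for the limit of \eqref{transv} as $Z\to0$.
\item Unless $Z$ is constant, $|S_2|$ is not constant on any time interval.
\end{enumerate}
\end{lemma}

\begin{proof}
If \eqref{transv} is not controllable on an interval, then the line $i\bar F\real$ is carried by the homogeneous system wherever $F\neq0$. This means that
\[
\ca{D}=3\re\big(F\big/\,\ol{F\sin^2Z}\big)+\frac d{dt}\arg F
\]
vanishes there. By analyticity $\ca{D}$ then vanishes along the whole orbit and at its limit points. At the saddles $\ca{D}=4$. Every orbit in $\ca{Z}$ that does not accumulate at a saddle contains a point $iy$ with $y>0$. There $S=S_1(iy)$ is real and increasing in $y$, and
\[
\ca{D}=\frac3{\sinh^2y}-V\Big(3\coth y-\tanh y+\frac{S_y}S\Big),\qquad V=\coth y+\coth2y\in(2,2\coth y).
\]
If $S<0$, then $-S_y/S\geq2\coth y$, so that $\ca{D}\geq1/\sinh^2y$. If $S>0$, then $\sinh^2y>3$ and $\ca{D}<1-4$. If $S=0$, then $e^J>10$, and the orbit also contains a point $\pi/2+iy$ with $\cosh^2y>3$. At that point $S=S_1(\pi/2+iy)\geq\frac{15}8\sech^2y$ and $S_y\geq-2\tanh y\sech^2y$, while $\coth y<\frac32\tanh y$. Hence
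\[
\ca{D}=-\frac3{\cosh^2y}-(\tanh y+\coth2y)\Big(3\tanh y-\coth y+\frac{S_y}S\Big)<0 .
\]
Thus \eqref{transv} is always controllable.

Controllability is an open condition, so uniformity follows by compactness once we check the two ends. As $Z\to0$, the coefficients of \eqref{transv} converge to those of a system with $|Z|^2\ca{D}=3/2$. As $\im Z\to\infty$, the homogeneous part tends to zero and $F=\frac83ie^{2iZ}+O(\mu^2)$, so that $F/\mu$ rotates uniformly. This proves (1).

In the variable $w=\sin^2Z$ an orbit lies on a level curve of $|w^3(1-w)|$, while the level curves of $|S_2|$ are circles or lines. If $|w^3(1-w)|$ were constant on an arc of one of them, reflection in that circle or line would send both zeros $0$ and $1$ to the only pole $\infty$. This proves (2).
\end{proof}

\section{Self-steering clusters}

In the first subsection we define hierarchical clusters and a feedback law that links their levels. In the second we show that a cluster keeps its shape and delivers, on average, the quadrupole that is asked of it.

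We use three small parameters. First $\eta$ is a small absolute constant, then $\delta$ is small in terms of $\eta$, and then $r$ is small in terms of $\delta$. We put $\eps=r^2$. The constants $c$, $C$ and those in $O(\cdot)$ are absolute, and $o(1)$ refers to $r\to0$ with $\eta$ and $\delta$ fixed. No estimate depends on the depth of the hierarchy.

\subsection{Clusters and the feedback law}

A \emph{cluster} of depth $1$ consists of three point vortices of equal positive mass. A cluster of depth $n$ consists of three clusters of depth $n-1$ and equal mass. In both cases the three members are called its \emph{children}. For a cluster of mass $\gamma$ and centroid $X$, let $R^2$ and $q$ be the averages of $|z-X|^2$ and $(z-X)^2$ over its vortices. We call $q$ the quadrupole.

Each cluster is assigned a \emph{nominal size} $\rho(t)$, and its children are assigned $r\rho$. If the children have centroids $X_j$, we set
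\[
\xi_j=\frac{X_j-X}\rho,\qquad P=\frac q{\rho^2},\qquad d\tau=\frac{\gamma\,dt}{3\rho^2},\qquad d\sigma=3\eps\,d\tau .
\]
The fast time $\tau$ of a cluster is the slow time $\sigma$ of its children.

A cluster receives an \emph{input}, consisting of a strain $e(\sigma)\in\complex$ and a request $\alpha(\sigma)\in[0,1]$. We call the input \emph{admissible} if the following conditions hold.
\begin{itemize}
\item The conjugate velocity induced by all the vortices outside the cluster, including its periodic images, has complex derivative $i\eps\gamma\rho^{-2}(e+O(r))$ on the disk $|z-X|\leq2\rho$.
\item $|e|\leq C$, the functions $e$ and $\alpha$ are $C$-Lipschitz in $\sigma$, and $|d\log\rho/d\sigma|\leq\delta$.
\item $\int|e|^2\,d\sigma\geq\eta^9$ over every unit interval.
\end{itemize}
We want the mean of $P$ to be $-\kappa\alpha\bar e$, for an absolute constant $\kappa>0$. A quadrupole of this form feels no torque from the strain, which is why it can be sustained indefinitely.

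The feedback law has two settings, a bias $b\in[-\eta^2,\eta^2]$ and a floor $f\in[\eta^2,\eta]$. They may vary with $\sigma$ at speed at most $\delta$. Except in Subsection \ref{matching}, $b=0$ and $f=\eta$. In the coordinates of Lemma \ref{resonance}, with $c_1=-18h_*c_0\,\partial_h\nu(h_*)>0$, define
\begin{gather*}
p=\nu(h)/r,\qquad\beta=\log(R/\rho)-b,\qquad W=(1+i\beta)e,\\
E=\tfrac12p^2-c_1\re(We^{i\theta}).
\end{gather*}
We will see that $(\theta,p)$ moves like a pendulum with energy $E$. For $E>c_1|W|$, the mean of $e^{i\theta}$ over the circle with weight $(E+c_1\re(We^{i\theta}))^{-1/2}$ has the form $-c_1\ol W\,G(E,|W|)$. Here $G$ is analytic in $1/E$ and $|W|^2$, and $G=1/(4E)+O(E^{-3})$. If $\kappa$ is small, the implicit function theorem therefore defines a smooth function $E^*$ of $(\alpha+f,W)$ by
\begin{equation}\label{target}
c_0c_1\,G(E^*,|W|)=\kappa(\alpha+f),
\end{equation}
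and $E^*$ is comparable to $1/(\alpha+f)$. Let $E_0$ be an absolute upper bound for $c_1|W|+1$ when $|\beta|\leq1$. We fix $\kappa$ so small that $E^*\geq3E_0$.

We allow one variant, also needed only in Subsection \ref{matching}. During the last $\sqrt r$ units of $\sigma$ before the evolution is stopped, $E^*$ may be replaced by a linear interpolation in time between $E^*$ and a constant in $[E_0,\eta^{-3}]$.

The cluster passes to its $j$th child the strain $e_j(\xi)$ and the request
\begin{equation}\label{feedback}
\alpha_j=(\lambda w_j)_+,\qquad w_j=-c_2\,\ca{L}|e_j|^2,
\end{equation}
where $\lambda$ is $(E-E^*)/\delta$ truncated to $[-1,1]$. The constant $c_2>0$ is chosen so that $|w_j|\leq1$ when $N\geq1/2$ and $h\geq1/4$.

All the vortices move by the point vortex system, with one exception. The children of a cluster of depth $1$ have no quadrupole, and we add to their equations for $\ol{\xi_j}{}'$ the force
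\begin{equation}\label{force}
\frac\eps i\sum_{k\neq j}\frac{P_j+P_k}{(\xi_j-\xi_k)^3},\qquad P_j=-\kappa\alpha_j\bar e_j .
\end{equation}
These three terms add up to zero, and they preserve $N$ because $P_je_j$ is real. So the force does not enter the equations for the centroid or for $R$ of any cluster. The resulting system of differential equations is locally Lipschitz.

Suppose that a cluster has $N$ near $1$ and $h\geq1/4$, that the same holds for its descendants, and that its strain satisfies the first condition above. Then it lies in the disk $|z-X|\le2\rho$. Taylor expansion about the centroids of the children gives
\begin{equation}\label{shape}
\ol{\xi_j}{}'=\frac1i\sum_{k\neq j}\Big[\frac1{\xi_j-\xi_k}+\eps\frac{P_j+P_k}{(\xi_j-\xi_k)^3}\Big]+3i\eps e\,\xi_j-\frac{\rho'}\rho\,\ol{\xi_j}+O(r^3).
\end{equation}
Interactions within a cluster preserve $R$ exactly. Since $P=Q+O(\eps)$ and $R^2/\rho^2=N+O(\eps)$, we also have
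\begin{equation}\label{size}
\frac d{d\sigma}\log R=-\im(eQ/N)+O(r).
\end{equation}

\subsection{The response of a cluster}

We say that a cluster is \emph{started} when its feedback \eqref{feedback} is switched on. We do this only if its children are point vortices or have been started, if their inputs remain continuous, and if at that moment
\begin{equation}\label{start}
p>0,\qquad|E-E^*|\leq\delta,\qquad|\beta|\leq\eta^3 .
\end{equation}
A cluster of depth $1$ satisfying \eqref{start} is obtained by taking $N=1$ and a suitable $h$.

\begin{proposition}\label{engine}
Suppose that every started cluster has an admissible input for as long as it has no started parent. Then every started cluster satisfies
\begin{equation}\label{order}
p\geq1,\qquad|E-E^*|\leq2\delta,\qquad|\beta|\leq2\eta^3
\end{equation}
at all later times. Moreover, on every interval of $\sigma$-length at most one,
\begin{equation}\label{deliver}
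\Big|\int(P+\kappa\alpha\bar e)\,d\sigma\Big|\leq C\eta .
\end{equation}
\end{proposition}

Integration by parts extends \eqref{deliver} to integrals against bounded Lipschitz weights. We use this without further comment.

\begin{proof}
Assume that \eqref{order} holds for all clusters up to some time. We prove \eqref{deliver} and strict inequalities in \eqref{order}. The proposition then follows by continuity. The strict bound on $p$ is immediate from $E\geq E_0-2\delta$.

\emph{Step 1: all inputs are admissible.} Consider a cluster with admissible input. By \eqref{order} we have $h=h_*+o(1)$ and $N=1+O(\eta^2)$. By \eqref{shape}, $h'$ and $N'$ are $O(\eps)$, and
\begin{equation}\label{angles}
\varphi'=\Omega(h)/N+O(\eps),\qquad\theta'=rp/N+O(\eps),\qquad p'=O(r).
\end{equation}
Also $W'=O(\eps)$, and $(E^*)'=o(r)$ even during the final interpolation. Hence $E'$ and $\lambda'$ are $o(1)$. It follows that $e_j$ and $\alpha_j$ are Lipschitz in $\tau$ with an absolute constant. The strain on the $j$th child is $e_j+O(r)$ from its two siblings and $O(\eps)$ from everything else, and $|e_j|\geq c$. So the inputs of the children are admissible, with constants that do not depend on those of the parent. By induction, all inputs are admissible.

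\emph{Step 2: the mean quadrupole.} During one period of $\varphi$ the trajectory stays within $o(1)$ of a free orbit on the level $h_*$, so the mean of $Q/N$ is $c_0e^{i\theta}+o(1)$. By \eqref{angles}, $\theta$ is increasing, and one turn of $\theta$ takes $\sigma$-time $O(r)$. During a turn $N$, $W$ and $E^*$ change by $o(1)$, and
\[
\theta'=\frac rN\big(2E^*+2c_1\re(We^{i\theta})\big)^{1/2}(1+O(\delta)).
\]
By \eqref{target}, the mean of $Q/N$ over the turn is $-\kappa(\alpha+f)\ol W+O(\delta)$. An incomplete turn and the final interpolation last only $o(1)$ in $\sigma$. Thus, on intervals of length at most one,
\begin{equation}\label{fine}
\int\big(Q/N+\kappa(\alpha+f)\ol W\big)\,d\sigma=O(\delta).
\end{equation}
This implies \eqref{deliver}.

\emph{Step 3: the size.} By \eqref{size} and \eqref{fine}, the increment of $\beta$ over such an interval is
\[
-\kappa\int(\alpha+f)|e|^2\beta\,d\sigma+O(\delta).
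\]
Take $\delta\ll\eta^{14}$. As long as $|\beta|\geq\eta^3$, the quantity $|\beta|$ decreases over each unit interval and gains at most $O(\delta)$ over a shorter one. Hence $|\beta|\leq\eta^3+O(\delta)$.

\emph{Step 4: the pendulum energy.} The free flow has the form $\ol{\xi_j}{}'=(2/i)\,\partial\ca{H}/\partial\xi_j$, with $\ca{H}=\sum_{j<k}\log|\xi_j-\xi_k|$. Freeze $e$ and $\alpha_j$, and replace $P_j$ by $-\kappa\alpha_j\bar e_j$. The strain and quadrupole terms in \eqref{shape} then come from the Hamiltonian
\[
\ca{G}=-\tfrac92\eps\re(eQ)+\tfrac14\kappa\eps\sum\alpha_j|e_j|^2 .
\]
They change $\ca{H}$ at the rate $-\ca{L}\ca{G}$ and $N$ at the rate $-6\eps\im(eQ)$. Now $\log h=2\ca{H}-3\log N-\log27$, and $h$ is unaffected by the dilation term. So these terms give
\begin{equation}\label{hdot}
\frac{h'}h=9\eps\re(e\,\ca{L}Q)+18\eps\im(eQ/N)+\frac{\kappa\eps}{2c_2}\sum\alpha_jw_j .
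\end{equation}
We average over one period of $\varphi$, whose length is bounded by an absolute constant. By \eqref{deliver} for the children, or by \eqref{force}, the replacement of $P_j$ costs $O(\eta\eps)$. The first term in \eqref{hdot} has mean $o(\eps)$, because $Q$ is periodic on the level $h_*$. In the last term $\alpha_jw_j=\lambda(w_j)_\pm^2$, where $\pm$ is the sign of $\lambda$. Each $w_j$ has mean zero on the free orbit and does not vanish identically. Therefore the mean of $p'$ is
\[
r\big[-c_1\im(e\,e^{i\theta})-c_\pm\lambda+O(\eta)\big],
\]
with absolute constants $c_\pm>0$. In $E'=pp'+c_1\im(We^{i\theta})\theta'+O(\eps)$ the strain terms cancel up to $O(\eta rp)$. So the mean of $(E-E^*)'$ is
\[
rp\,\big[-c_\pm\lambda+O(\eta)\big].
\]
Thus $|E-E^*|$ decreases over any period on which it is at least $\delta$. Within a period it varies by $o(1)$. Hence $|E-E^*|\leq\delta+o(1)$.
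\end{proof}

{\bf Remark:} The argument closes for the following reason. To alter its mean quadrupole by an amount of order one, a cluster has to change $h$ only by an amount of order $r$. It has $\tau$-time $1/\eps$ to do so, and in that time its children could change $h$ by an amount of order one.

\section{Rows of clusters}

This section also has three parts. The first contains preliminaries. The second shows that three rows can be merged into one or driven apart. In the third we steer a configuration exactly onto a prescribed one, at all levels of the hierarchy at once. From now on $D$ is a large constant, chosen after $r$, and $C_\eps$ denotes constants that depend on $\eta,\delta,r$ but not on $D$.

\subsection{Rows at rest, and passage near a saddle}

A \emph{row} of period $\pi\ell$ is a started cluster together with its translates by $\pi\ell\mathbb{Z}$. If the cluster has mass $\gamma$, we pass to \emph{cell units} by measuring length in units of $\ell$ and time in units of $\ell^2/\gamma$. The period is then $\pi$ and the mass is one. At vertical distance $y\geq1$ a row induces a constant horizontal velocity, up to an error $O(e^{-2y})$.

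A row is \emph{at rest} if its cluster has the input $\alpha=0$, $e=\rho^2/(3\eps)$, which is the strain due to its own translates. Such a row may still travel with the ambient flow. If the other rows are at distance at least $D/2$, this input is admissible for every slowly varying $\rho\in[\eta^2r/2,\,3r]$. So a row at rest can be given any nominal size in this range within time $C_\eps$.

Below we sometimes switch between two formulas for $e$ that differ by $O(r)$, and we switch requests on and off. This is always done by interpolation over a unit of $\sigma$, so that the inputs remain admissible.

Near a nondegenerate saddle of a planar Hamiltonian flow we choose coordinates $Y=(Y_+,Y_-)$ in which the Hamiltonian minus its critical value is $Y_+Y_-$, with $Y_+$ expanding. Let $\Phi$ be the time-one map.

\begin{lemma}\label{saddle}
Given $c>0$, there is a neighborhood of the saddle in which the following holds for small $\eta$ and $\eps$. If $Y^{n+1}=\Phi(Y^n)+O(\eta\eps+\eps|Y^n|)$ and $|Y^0_+|\geq c\eps$, then $Y^n_+$ keeps its sign, the sequence leaves the neighborhood after $O(\log(1/|Y_+^0|))$ steps, and $\sum|Y^n|\leq C$ until it leaves.
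\end{lemma}

\begin{proof}
The axes are invariant, so $\Phi$ multiplies $Y_+$ by a factor at least $1+c'$ and $Y_-$ by a positive factor at most $1-c'$, for some $c'>0$. In a small neighborhood the error is less than $cc'\eps/2$. Hence $|Y^n_+|$ grows geometrically, and $|Y^n_-|\leq(1-c')^n|Y^0_-|+O(\eps)$.
\end{proof}

\subsection{Merging and separating rows}

We now use $X_j$, $Z$ and $\zeta$ for the centroids of three rows, in cell units.

\begin{proposition}\label{moves}
There is an absolute constant $A$ with the following property. Consider three rows whose clusters have mass one and nominal size $r/2$, with $|\zeta|\leq A\eta\eps$. Suppose that, on the horizontal strip extending one unit beyond these rows, any other rows induce the conjugate velocity $U+\ca{V}$, where $U$ is a real constant and $|\ca{V}|\leq\eps^3e^{-2H}$. Then admissible inputs can be chosen to achieve either of the following, in time at most $C_\eps e^{2H}$ and with $|\im Z|\leq H+1$ throughout.
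\begin{enumerate}
\item[(a)] Suppose that initially $\im Z=H\geq D-1$, or that $Z=\pi/3$ and $H=0$. Then the three clusters become the children of one started cluster, which forms a row at rest of nominal size $r/2$.
\item[(b)] Suppose that initially $D-1\leq\im Z<H$. Then $\im Z$ rises to $H+O(\eta\eps)$ without falling below $D-2$, and at the end $|\zeta|\leq A\eta\eps$ again.
\end{enumerate}
In both cases the common centroid moves with velocity $U+O(\sup|\ca{V}|)$.
\end{proposition}

\begin{proof}
The last assertion holds because $\cot$ is odd. For the rest we argue under the assumptions that $Z$ stays near $\ca{Z}$ and that $\zeta/s=O(\eta\eps)$. Steps 2--4 show that these assumptions persist.

\emph{Step 1: the equations.} With $s$, $\mu$, $\sigma$ as in \eqref{units}, give the $j$th cluster the nominal size $rs$ and the strain $s^2S_j(Z)$. Its slow time is then $\sigma$. Taylor expansion gives
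\begin{equation}\label{rows}
\dot{\ol X}_j=U+\frac1i\sum_{k\neq j}\Big[\cot(X_j-X_k)+\frac{q_j+q_k}2\cot''(X_j-X_k)\Big]+O\Big(\frac{r^3\mu}s\Big).
\end{equation}
In particular $dJ/d\sigma=O(\eps\mu)$, so $s$ varies slowly. The moduli $|s^2S_j|$ have isolated zeros, do not vanish at the saddles, and have positive limits at both ends of $\ca{Z}$. So the inputs are admissible for all uniformly Lipschitz requests. By Proposition \ref{engine}, over a unit of $\sigma$ we may replace $q_j$ by $-\kappa\eps\alpha_js^4\bar S_j$, at the cost of errors $O(\eta\eps\mu s)$ in $Z$ and $\zeta$.

\emph{Step 2: keeping the symmetry.} After this replacement, the linearization of \eqref{rows} for $Y=\zeta/s$ is \eqref{transv}, with $a=\frac34\kappa\eps(\alpha_1-\alpha_3)$. Over a unit of $\sigma$ its homogeneous solution operator is $\mathrm{Id}+O(\mu)$. By Lemma \ref{control} there is a control $a=O(|Y|)$ that takes $Y$ to $(1-\mu)Y$ in the linear system. We realize its positive part with $\alpha_1$ and its negative part with $\alpha_3$. The nonlinear terms are $O(\eps^2\mu)$, so the true value at the end of the step is $(1-\mu)Y+O(\eta\eps\mu)$, with a constant independent of $A$. For large $A$, the bound $|Y|\leq2A\eta\eps$ therefore persists from step to step. The requests used are $O(\eta)$, and their effect on $Z$ can be included in the errors. We run this procedure throughout Steps 3 and 4.

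\emph{Step 3: changing $J$.} The request $\alpha_2$ adds $\frac14\kappa\eps\alpha_2s^4|S_2|^2$ to the Hamiltonian $J$ of \eqref{sym}. Over a unit of $\sigma$ the increment of $J$ is therefore
\begin{equation}\label{dJ}
-\frac{\kappa\eps}4\int\alpha_2s^4\,\frac{d|S_2|^2}{d\sigma}\,d\sigma+O\big(\eta\eps\mu\sup s|\nabla J|\big),
\end{equation}
where the derivative is taken along \eqref{sym}. Each periodic orbit crosses the positive imaginary axis once per revolution, and the derivative in \eqref{dJ} is odd about the crossing. By Lemma \ref{control} it takes both signs nearby. A pulse in $\alpha_2$ near the crossing can thus change $J$ by any prescribed amount in $[-c\eps\mu,c\eps\mu]$, up to $O(\eta\eps\mu)$. The constant $c$ is uniform outside any fixed neighborhood of $Z=0$, by compactness and because
\[
|S_2|^2=\tfrac19-\tfrac{16}3\re e^{2iZ}+O(\mu^2)\qquad\text{as }\im Z\to\infty.
\]
Away from the saddles, the error over a whole revolution is also $O(\eta\eps\mu)$. So we can move $J$ up or down by a fixed multiple of $\eps\mu$ per revolution. Since $J=4\im Z-\log16+O(\mu)$ for large $\im Z$, this proves (b).

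Near $Z=0$ the first term in \eqref{dJ} is only of order $\eps|Z|^2$, and we need a better variable. Let $X$ be the centroid of the three clusters, and integrate over these three clusters to define
\[
I=\frac12\int|z-X|^2\,d\omega,\qquad K=I+e^{2J/3}-|Z|^2 .
\]
Then $K=e^{2J/3}(1+O(\eps))$. Also $e^{2J/3}-|Z|^2=-\frac23|Z|^2\re Z^2+O(|Z|^6)$, and this function has gradient $O(|Z|^3)$. Up to $O(\eps^3|Z|^2)$,
\[
\dot I=\frac12\im\iint(z-z')\cot(z-z')\,d\omega\,d\omega,
\]
and $w\cot w=1-w^2/3+O(w^4)$. For three point vortices with $\zeta=0$ we would have $\dot K=0$. The offset $\zeta$, the field $\ca{V}$ and the moments of order three or more contribute $O(\eta\eps|Z|^2)$ to $\dot K$. The quadrupoles enter linearly, with bounded Lipschitz coefficients, so their replacement also costs $O(\eta\eps|Z|^2)$ on average. It remains to find the effect of $q_2=\vartheta Z^2(1+O(|Z|^2))$, where $\vartheta=-\frac89\kappa\eps\alpha_2$. To leading order it adds $-\vartheta\im Z^2$ to $\dot I$. It adds $i\vartheta/\bar Z$ to $\dot Z$, and hence $\frac43\vartheta\im Z^2$ to the derivative of $e^{2J/3}-|Z|^2$. On average, then,
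\[
\dot K=-\tfrac8{27}\kappa\eps\alpha_2\big(\im Z^2+O(|Z|^4)\big)+O(\eta\eps|Z|^2).
\]
In a fixed neighborhood of $0$ we can therefore lower $K$ by $c\eps K^2$ per revolution.

\emph{Step 4: crossing the separatrix.} Near the level $J_c$, a pulse can lower $J$ by any amount up to $c\eps$. We choose each decrement between $c\eps/8$ and $c\eps$, in such a way that afterwards $|J-J_c|\geq c\eps/4$. Lemma \ref{saddle} then applies at each saddle met before the next pulse. It shows that $Z$ follows its level curve and, together with \eqref{dJ}, that $J$ changes only by $O(\eta\eps)$ between pulses. Thus $J$ crosses $J_c$ during a pulse. At that time $Z$ is near the imaginary axis, so it is captured by the well around $0$.

If we start at $Z=\pi/3$, we first need a push. The linearization of \eqref{sym} there is $\dot{\ol Y}=4iY$, whose eigendirections are the diagonals. By \eqref{rows}, the request $\alpha_2$ pushes $Z$ vertically. Equal requests $\alpha_1=\alpha_3$ push it the opposite way, since $\cot''(2\pi/3)=-\cot''(\pi/3)$. So in one unit of $\sigma$ we can make $|Y_+|\geq c\eps$, with either sign. We choose the sign for which $Z$ leaves along the upper boundary of the well around $0$, and we continue as above.

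In this way $s$ decreases to $\eta^2r(1+o(1))$ within time $C_\eps e^{2H}$. We replace $X_1$ and $X_3$ by translates in opposite directions, which does not move the centroid, so that $Z$ is near $0$ in $\complex$.

\emph{Step 5: starting the new cluster.} Regard the three clusters as the children of a new one, with constant nominal size $\rho=s$. Its shape obeys \eqref{shape}, with $e=\rho^2/(3\eps)=O(\eta^4)$ and initially $N=1+O(\eps)$. Give the children the strains $e_j(\xi)$. The shape lies within $O(\eta\eps)$ of a collinear saddle. By the limiting case of Lemma \ref{control}, one unit of control makes $|Y_+|\geq c\eps$ at this saddle. From then on we use $\alpha_j=(w_j)_+$.

By \eqref{hdot}, over a unit of $\tau$ the increment of $h$ is at least
\[
c\eps\int\sum(w_j)_+^2\,d\tau-C\eta\eps\sup|\nabla h|.
\]
Between two saddles some $|e_j|$ decreases by a definite amount, so $h$ gains at least $c\eps$. Near a saddle $w_j=O(|Y|)$, so Lemma \ref{saddle} applies, and $h$ loses at most $O(\eta\eps)$. The $n$th passage takes $\tau$-time $O(1+|\log(n\eps)|)$. Hence $h$ approaches $h_*$ from below in $\tau$-time $O(1/\eps)$. By \eqref{size}, $\log(R/\rho)=O(\eta^4)$ during this time.

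As $h$ approaches $h_*$, the variable $p$ falls from large positive values. We start the new cluster, at rest, at the first time when $E-E^*=\delta$. Then \eqref{start} holds and $\lambda=1$, so the requests to the children are continuous. Finally we change the nominal size to $r/2$.
\end{proof}

Case (a) with $Z=\pi/3$ will be called \emph{tripling}. A row at rest of period $\pi\ell$ is brought to nominal size $3r\ell/2$ and regarded as three rows of period $3\pi\ell$. These have $Z=\pi/3$ and $\zeta=0$, and they merge into one row of period $3\pi\ell$.

\subsection{Exact matching}\label{matching}

A \emph{standard state} consists of three rows at rest, of period $\pi$, whose clusters have mass one, nominal size $r/2$ and equal depths. We require that their common centroid be real, that $\im Z=D+O(\eta\eps)$, and that $\zeta=O(\eta\eps)$.

\begin{proposition}\label{match}
Let $\ca{S}$ and $\ca{S}'$ be standard states of the same depth. The evolution from $\ca{S}$ can be continued so that, at some time $t_*\in[e^{2D},e^{2D}+\pi]$, it coincides with a horizontal translate of the image of $\ca{S}'$ under $z\mapsto-\bar z$. Throughout, $\im Z=D+O(\eps)$ and $\zeta=O(\eps)$.
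\end{proposition}

\begin{proof}
We use the Poincar\'e-Miranda theorem \cite{miranda}: a continuous map from a box in $\real^n$ to $\real^n$ has a zero if, for each $j$, its $j$th component has opposite signs on the two faces normal to the $j$th axis.

Translate the target so that the two centroids agree. The reflection preserves $R$ and $h$ for every cluster. So every cluster of the target, after relabeling, lies in the domain of Lemma \ref{resonance} and satisfies
\begin{equation}\label{aim}
|\log(R/\rho)|\leq2\eta^3,\qquad2E_0\leq p^2/2\leq C/\eta .
\end{equation}
It suffices to match $X_1$ and $X_3$, together with $(R,p,\varphi,\theta)$ for every cluster. Indeed, the values of $R$ for a cluster and for its children determine $N$. Choose $t_*$ so that $X_1(0)+2t_*$ and $X_3(0)-2t_*$ are within $O(\eta\eps)$ of their targets, modulo $\pi$.

For parameters $a_1,a_3\in[-\frac12,\frac12]^2\subset\complex$, give the three rows the requests
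\[
\alpha_1=\big(\re(a_1e^{-2i\re(X_2-X_1)})\big)_+,\quad\alpha_2=0,\quad
\alpha_3=\big(\re(a_3e^{-2i\re(X_3-X_2)})\big)_+,
\]
and keep their strain $e=1/12$. With $\mu=e^{-2D}$,
\[
\dot{\ol X}_3=-2-2e^{2i(X_3-X_2)}\big(1-2q_2-2q_3+O(r^3)\big)+O(\mu^2),
\]
and there is a similar equation for $X_1$. The phase of the exponential rotates at the rate $-4+O(\mu)$, so the exponential alone integrates to $O(\mu)$ over $[0,t_*]$. This gives the last assertion of the proposition. By Proposition \ref{engine}, $q_j=-\kappa\eps\alpha_j/48+O(\eta\eps)$ on average. The mean of $e^{i\phi}(\re(ae^{-i\phi}))_+$ over $\phi$ is $a/4$. Hence
\[
\begin{aligned}
X_3(t_*)&=X_3(0)-2t_*-\kappa\eps\bar a_3/48+O(\eta\eps),\\
X_1(t_*)&=X_1(0)+2t_*+\kappa\eps\bar a_1/48+O(\eta\eps).
\end{aligned}
\]
This gives the sign conditions for the four real coordinates of $X_1$ and $X_3$.

Each cluster receives four parameters of its own: $b_1,b_2\in[-\eta^2,\eta^2]$, $f_1\in[\eta^2,\eta]$ and $E_1\in[E_0,\eta^{-3}]$. During the first $1/\delta$ units of its time $\sigma$, its settings $(b,f)$ move linearly from $(0,\eta)$ to $(b_1,f_1)$. During the last $1/\delta$ units, $b$ moves to $b_2$. At the very end, $E^*$ is interpolated to $E_1$. Since $D$ is large, these transitions take a negligible fraction of the time. Let $\tau_*$ be the total $\tau$-time of the cluster, which does not depend on the parameters. Proposition \ref{engine} and \eqref{angles} give the following, whatever the values of all the other parameters.
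\begin{itemize}
\item At time $t_*$, $\log(R/\rho)=b_2+O(\eta^3)$. By \eqref{aim}, this lies on opposite sides of its target for $b_2=\pm\eta^2$.
\item At time $t_*$, $|p^2/2-E_1|<E_0$. By \eqref{aim}, $p$ is below its target for $E_1=E_0$ and above it for $E_1=\eta^{-3}$.
\item The total increment of $\varphi$ is $\Omega(h_*)\tau_*(1-2b_1+O(\eta^3))$. Its ranges for $b_1=\pm\eta^2$ are separated by a gap longer than $4\pi$. We choose the lift of the target angle in this gap.
\item For $f_1=\eta$, the total increment of $\theta$ is at most $Cr\tau_*\eta^{-1/2}$. For $f_1=\eta^2$ it is at least $cr\tau_*\eta^{-1}$, because the request to the cluster is $o(1)$ during a fixed fraction of the time. For the three rows this last fact is evident. For a child it follows from \eqref{feedback}, since $w_j$ takes both signs in each period while $\lambda$ changes by $o(1)$. Again we choose the lift of the target in the gap.
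\end{itemize}
The final state depends continuously on the parameters, so the Poincar\'e-Miranda theorem applies.
\end{proof}

\section{The main theorem}

We now have all the operations that we need.

\begin{theorem}\label{main}
Let $\omega_0=dx\otimes\delta_0$ be the flat vortex sheet on the cylinder, and let $d\in(1,2]$, $d_0>0$ and $T_0>0$. There are a time $T\in(0,T_0)$, a compactly supported probability measure $m$ on $\real$, and a solution $\omega$ in Delort's class with $\omega(0)=\omega_0$, such that the following hold.
\begin{enumerate}
\item For $0<t<T$, the support of $\omega(t)$ is a Cantor set of Hausdorff dimension less than $d_0$. The principal value of the integral \eqref{BS} exists at no point of this set.
\item For $t\geq T$, $\omega(t)=dx\otimes m$, and its support has Hausdorff dimension $d$.
\item $\ca{E}(\omega(t))<\ca{E}(\omega_0)$ for all $t>0$, and $u(t)-u_0\to0$ in $L^2$ as $t\to0$.
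\end{enumerate}
\end{theorem}

Our operations can only lengthen the period. We therefore run one evolution from the flat sheet and another from the final shear flow, bring both to standard states, and join the first to the reversal of the second.

\begin{proof}
We may multiply $\omega$ by a constant if we rescale time, and we may shrink space and time by a common integer factor. So we normalize the total mass to be $3$ and ignore $T_0$. Take $r$ so small that $d_*=\log3/\log(1/r)<\min\{d_0,1\}$.

\emph{Step 1: the shear flow.} Put
\[
y_1=D,\qquad y_{k-1}=3^{1/(d-1)}(1+k^{-1/3})\,y_k\quad(k\geq2).
\]
Let $m$ be the law of $\sum_kj_ky_k$, where the $j_k$ are independent and uniform in $\{-1,0,1\}$. Call the $3^k$ sums $\sum_{i\leq k}j_iy_i$ the heights of generation $k$. They form triples of spacing $y_k$. Since $y_{i-1}\geq3y_i$ for all $i$, different triples are at distance at least
\begin{equation}\label{gap}
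y_{k-1}-2y_k\geq(1+3k^{-1/3})\,y_k .
\end{equation}
The support of $m$ is covered by $3^k$ disjoint intervals of length $y_k$ and mass $3^{-k}$, and $k\log3/\log(1/y_k)\to d-1$. These coverings and the mass distribution principle show that the support of $dx\otimes m$ has dimension $d$. Note also that
\begin{equation}\label{summable}
3^ky_k\leq CD\exp(-ck^{2/3}).
\end{equation}
Let $\ell_k$ be the power of $1/3$ for which $H_k=y_k/\ell_k$ lies in $[Dk^{1/3},3Dk^{1/3})$. Then $\ell_1=1$ and $\ell_k\leq\ell_{k-1}/3$.

\emph{Step 2: from the shear flow to a standard state.} Fix $n$. At the heights of generation $n$ place equal rows at rest, of period $\pi\ell_n$, depth $1$ and nominal size $r\ell_n/2$, with centroids on the imaginary axis. For $k=n,n-1,\dots,2$, do the following. First merge each triple of rows of generation $k$, by Proposition \ref{moves}(a). Then apply tripling to all the rows, repeatedly, until the period is $\pi\ell_{k-1}$. Each operation begins simultaneously for all rows, and those that finish early wait at rest.

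We check the hypotheses of Proposition \ref{moves}, in cell units. During the merging of generation $k$, \eqref{gap} shows that different triples stay at distance at least $H_k+3D-O(1)$. So $|\ca{V}|\leq Ce^{-2H_k-6D}$, during a time $C_\eps e^{2H_k}$. During a tripling, $|\ca{V}|\leq Ce^{-2D}$, during a time $C_\eps$. For large $D$ the hypothesis on $\ca{V}$ holds in both cases.

If $\ca{V}$ were zero, each row of generation $k$ would have its centroid at $iy+Ut$. Here $y$ is its height and $U$ is the mass above it minus the mass below it. Within a triple these positions are in arithmetic progression, and their mean is the corresponding position of generation $k-1$. So we would have $\zeta=0$ at the beginning of every merging. An operation at period $\pi\ell$ displaces a centroid from this ideal position by at most $C_\eps e^{-2D}\ell$, and the periods grow geometrically. The accumulated displacement, in current cell units, is thus at most $C_\eps e^{-2D}\ll\eta\eps$. So the hypothesis on $\zeta$ holds too, and we end in a standard state.

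For rows of generation $k$ and period $\pi\ell$, the unit of time is $3^{k-1}\ell$. By \eqref{summable}, the total duration is at most
\begin{equation}\label{time}
C_\eps\sum_k\exp(6Dk^{1/3})\,3^k\ell_k<\infty .
\end{equation}
Let $M=M(n)$ be the number of mergings and triplings performed. The final depth is $M+1$.

\emph{Step 3: from the flat sheet to a standard state.} Take three equal rows at rest of period $\pi\ell$, where $\ell=3^{-M}$, with depth $1$, nominal size $r\ell/2$ and centroids $0,\pm iD\ell$. Separate them to $\im Z=3D+O(\eta\eps)$ by Proposition \ref{moves}(b), and then apply tripling to each row. The tripling divides $Z$ and $\zeta$ by $3$ through the change of units, and otherwise changes $\im Z$ and $\zeta$ by at most $C_\eps e^{-2D}$. We again have $\im Z=D+O(\eta\eps)$ and $|\zeta|\leq A\eta\eps$, now at period $3\pi\ell$. This takes time at most $C_\eps e^{6D}\ell$. After $M$ repetitions, and within a time bounded independently of $n$, we reach a standard state of depth $M+1$.

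\emph{Step 4: the limit.} Follow Step 3, then Proposition \ref{match}, and then a translate of the mirror image of Step 2, run backward. This gives a continuous motion $\omega_n(t)$, $0\leq t\leq T_n$, of positive point vortices in a fixed compact set. The times $T_n\geq e^{2D}$ are bounded. As $n\to\infty$, the measures $\omega_n(0)$ and $\omega_n(T_n)$ converge weakly to $\frac3\pi dx\otimes\delta_0$ and $\frac3\pi dx\otimes m$.

The only error in \eqref{weak} comes from \eqref{force}. A cluster of depth $1$ has mass $\gamma=3^{-M}$. Its three added velocities are $O(\gamma/\rho)$, sum to zero, and act at points $O(\rho)$ apart. They contribute $O(\gamma^2\|\psi\|_{C^2})$ per unit time, and there are $3/\gamma$ such clusters. So the error tends to zero.

Since $H_\psi$ is bounded, the $\omega_n$ are weakly equicontinuous. Along a subsequence, $T_n\to T$ and $\omega_n(t)\rightharpoonup\omega(t)$ for every $t<T$. The limit is weakly continuous, starts from the flat sheet, and tends to the shear flow as $t\to T$. We continue it by that steady flow.

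Fix $t\in(0,T)$. By \eqref{time} and Step 3, the operations with small period take little time, uniformly in $n$. So along a further subsequence the period $\pi\ell$ and the number of rows of $\omega_n(t)$ are constant, and the depth tends to infinity. In cell units, the largest started clusters have nominal size between $\eta^2r^2/2$ and $3r$. By \eqref{order}, the descendants of such a cluster $j$ levels down carry the fraction $3^{-j}$ of its mass each, have diameter at most $Cr^j$, and are at mutual distances at least $r^j/C_\eps$. These properties pass to the limit. Hence the support of $\omega(t)$ is a Cantor set of dimension $d_*$. If $\tilde\omega$ denotes $\omega(t)$ rescaled to period $\pi$ and mass $3$, then every disk $B_\varrho$ of radius $\varrho$ satisfies
\begin{equation}\label{frostman}
\tilde\omega(B_\varrho)\leq C_\eps\varrho^{d_*}.
\end{equation}
In particular $\omega(t)\otimes\omega(t)$ does not charge the diagonal, so $\iint H_\psi\,d\omega_n\,d\omega_n$ converges to $\iint H_\psi\,d\omega\,d\omega$ at time $t$. Dominated convergence in time gives \eqref{weak}.

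\emph{Step 5: the energy and the principal value.} Expanding $\Lambda$ in a Fourier series and using \eqref{frostman}, we get
\[
\iint\Lambda\,d\omega(t)\,d\omega(t)=\ell\iint\Lambda\,d\tilde\omega\,d\tilde\omega\leq C_\eps\ell .
\]
At every stage, the top third and the bottom third of the mass are at vertical distance at least $D\ell/2$. By \eqref{energy}, $\ca{E}(\omega(t))\leq(C_\eps-D)\ell<0$ for $0<t<T$, if $D$ is large. For $t\geq T$ only the negative term in \eqref{energy} is present, while the flat sheet has $\ca{E}=0$. Also $\ca{E}$ is bounded below, since the supports are bounded. So $\omega$ is in Delort's class. As $t\to0$ we have $\ell\to0$, and the horizontal average of $u$ converges boundedly to $u_0$ and equals it outside a fixed strip. This proves (3).

Finally, let $z$ belong to the support of $\omega(t)$, with $0<t<T$. Consider a deep cluster containing $z$, of mass $\gamma$ and nominal size $\rho$, with $z$ in its $j$th child. The truncations of \eqref{BS} at the radii $5r\rho$ and $5\rho$ differ by the contribution of the other two children. Its modulus is
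\[
\frac\gamma{3\rho}\Big(\Big|\sum_{k\neq j}\frac1{\xi_j-\xi_k}\Big|+O(r)\Big).
\]
The sum vanishes only if $\xi_j=0$, which would force $h=1/2$. So the difference is at least $c\gamma/\rho$, and this tends to infinity with the level because $3r<1$. The principal value therefore does not exist.
\end{proof}

\section{Final Remarks}

The equivalence theorem of \cite{LNS} assumes that the Euler solution is carried by a curve. Theorem \ref{main} shows that this assumption cannot be deduced from analytic data, a distinguished sign and the bound by the initial energy. In a single solution the dimension of the support drops from one to nearly zero and then rises to two, and in between there is no Birkhoff-Rott velocity at all.

Whether the support can acquire positive Lebesgue measure is not settled here. Our construction misses it narrowly. The quantity $3^ky_k$ is the total length of the intervals of generation $k$, and by \eqref{time} it also governs the time needed to create that generation. Finite total time therefore forces measure zero. This suggests that an example of positive measure would have to work at all scales simultaneously rather than one after another.

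It also remains to decide whether the support can have dimension two for limits of smooth Euler flows, or of Navier-Stokes flows, with strongly convergent data. The force \eqref{force} tends to zero in the weak formulation, but we do not know how to remove it from the approximations. Finally, we have used exact periodicity to reduce each operation to a problem with three clusters. A general curved sheet would require the simultaneous control of many different cells, which we have not attempted.

\end{document}
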